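\documentclass[a4paper,10pt]{amsart}

\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}
\numberwithin{equation}{section}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}[definition]{Remark}
\theoremstyle{plain}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{corollary}[definition]{Corollary}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\calI}{\mathcal{I}}
\newcommand{\calM}{\mathcal{M}}
\newcommand{\calH}{\mathcal{H}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\calP}{\mathcal{P}}
\newcommand{\calW}{\mathcal{W}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\Push}{\operatorname{Push}}
\newcommand{\sdl}{\\[0.3cm]}

\begin{document}

\title[On the minimal number of generators of the Torelli group]
{On the minimal number of generators\\ of the Torelli group}
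\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Birman--Craggs homomorphisms show that the Torelli group of a closed
oriented surface of genus $g\geq 3$ cannot be generated by fewer than
$\binom{2g+1}{3}$ elements. Johnson proved that this many generators suffice
in genus $3$, and Putman proved that the bound has the correct order of
growth. We prove that it is attained in every genus $g\geq 3$, and by bounding
pair maps. The main step is to generate the commutator subgroup of a surface
group by few orbits of the Torelli group. As an application, we obtain the rank
of the Torelli group for any number of punctures and boundary components.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Let $\Sigma_g$ be a closed, connected, oriented surface of genus $g$, and let
$\Sigma_g^1$ be the complement of an open disk in it. We write $\calM_g$ and
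$\calM_g^1$ for their mapping class groups, the boundary being fixed pointwise.
The \emph{Torelli groups} $\calI_g\subset\calM_g$ and
$\calI_g^1\subset\calM_g^1$ are the kernels of the actions on the first integral
homology group. Their basic elements are the \emph{BP-maps}
$T_\delta T_\varepsilon^{-1}$, where $\delta$ and $\varepsilon$ are disjoint
non-separating curves that cobound a subsurface. We are interested in the
\emph{rank} of these groups, that is, the least cardinality of a generating set.

Johnson proved in \cite{Jo83} that, for $g\geq 3$, finitely many BP-maps
generate $\calI_g$ and $\calI_g^1$. His work on the Birman--Craggs homomorphisms
\cite{Jo80a} gives the lower bounds
\begin{equation}\label{eq:lower}
\rk \calI_g\ \geq\ N_g
\quad\hbox{and}\quad
\rk \calI_g^1\ \geq\ N_g+2g+1,
\quad\hbox{where } N_g:=\binom{2g+1}{3}=\frac{4g^3-g}{3}.
\end{equation}
He later showed that these numbers are the ranks of the abelianizations
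\cite{Jo85}. The size of Johnson's generating sets is exponential in $g$. In
genus $3$, however, he brought it down to $N_3=35$ for the closed surface, so
that \eqref{eq:lower} is sharp in that case.

Johnson conjectured that cubically many generators suffice in general; see also
\cite[Problem~5.7]{Fa06}. Putman confirmed this by showing that
$\rk\calI_g\leq 57\binom{g}{3}$ \cite{Pu12}. Church and Putman improved the
bound to $\rk\calI_g^1\leq 42\binom g3$ \cite{CP15}, which is asymptotically
$21/4$ times the lower bound. The sharp form of the problem, which goes back to
Johnson and is discussed in \cite{FM12}, asks whether the Torelli group has the
same rank as its abelianization. As far as we know, the answer was not known for
any $g\geq 4$. We give it in every genus.\sdl
\textbf{Theorem~A.}
\emph{Let $g\geq 3$. Then
$$
\rk\calI_g=\frac{4g^3-g}{3}
\qquad\hbox{and}\qquad
\rk\calI_g^1=\frac{4g^3+5g+3}{3}.
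$$
Both groups have a generating set of minimal cardinality that consists of
BP-maps.}\sdl
For instance, $\calI_4$ has rank $84$, while the bound of \cite{CP15} is $168$.

The proof is given in Section~\ref{sec:A}. It is an induction on the genus,
starting from Johnson's result in genus $3$. Its framework comes from
\cite{Pu12}: the group $\calI_{h+1}$ is generated by the stabilizers of two
curves, and each stabilizer is generated by $\calI_h^1$ and a copy of the
commutator subgroup of
$$
\pi:=\pi_1(\Sigma_h^1,\star),\qquad \star\in\partial\Sigma_h^1.
$$
The group $[\pi,\pi]$ is not finitely generated, but $\calI_h^1$ acts on it, and
we have to count orbits without any loss. Let $\zeta\in\pi$ be the class of the
boundary. A \emph{handle loop} is an element of $\pi$ represented by a simple
loop that bounds a one-holed torus and is oriented like $\zeta$.\sdl
\textbf{Theorem~B.}
\emph{Let $h\geq 3$. There are $2h^2+h$ handle loops whose $\calI_h^1$-orbits,
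together with $\zeta$, generate the group $[\pi,\pi]$.}\sdl
This is proved in Section~\ref{sec:B}, where the loops are specified.

Our method shares some features with the computation of the second lower central quotient
of the Torelli group by Faes, Massuyeau and Sato \cite{FMS24}. They use the
equivariance of the ``Push'' map to read commutators of mapping classes in a
fundamental group. They also fix a symplectic basis, check a few relations on
the surface, and spread them by symplectic transformations and by the use of a
spare handle. In particular, they generate the Boolean quadratic polynomials
from five monomials in this way \cite[\S 2.2]{FMS24}. Those computations take
place in abelian groups. Our point is that a computation of the same kind can be
carried out in the free group $[\pi,\pi]$ itself. We use only two relations
between handle loops. Each has four terms and can be solved for any one of them,
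so commutativity is never needed. The number $2h^2+h+1$ is the dimension of the
space of Boolean quadratic polynomials in $2h$ variables
(see Remark~\ref{rem:Boolean}). Linear relations of a similar kind, with
rational coefficients, were studied by Minahan and Putman \cite{MP25}.

In Section~\ref{sec:further}, we deduce the rank of the stabilizer of a
non-separating curve (Corollary~\ref{cor:stabilizer}), and that of the Torelli
group of a surface with several punctures and boundary components
(Corollary~\ref{cor:general}).\\

\noindent
\textbf{Conventions.}
In a group, we write ${}^xy=xyx^{-1}$ and $[x,y]=xyx^{-1}y^{-1}$, so that
\begin{equation}\label{eq:comm}
[xy,z]={}^x[y,z]\,[x,z]
\quad\hbox{and}\quad
[x,yz]=[x,y]\;{}^y[x,z].
\end{equation}
Homology has integral coefficients unless stated otherwise, $\omega$ is the
intersection form, and $\Z_2:=\Z/2\Z$. Curves are simple and closed. Standard
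facts on mapping class groups are taken from \cite{FM12}.
\hfill $\blacksquare$

\section{Proof of Theorem~A}\label{sec:A}

In this section we deduce Theorem~A from Theorem~B and from the following two
published results.

\begin{theorem}[Johnson \cite{Jo80a,Jo83}]\label{th:Johnson}
(i) For $g\geq 3$, the group $\calI_g^1$ surjects onto the $\Z_2$-vector space
of Boolean polynomials of degree at most $3$ in $2g$ variables, which has
dimension $N_g+2g+1$.\\
(ii) The group $\calI_3$ is generated by $35$ BP-maps.
\end{theorem}

\begin{theorem}[Putman \cite{Pu12}]\label{th:Putman}
Let $g\geq 3$, and let $\alpha,\beta$ be curves in $\Sigma_g$ that meet
transversely in one point. Then $\calI_g$ is generated by the stabilizers
$(\calI_g)_\alpha$ and $(\calI_g)_\beta$ of their isotopy classes.
\end{theorem}

\subsection{The ``Push'' map}

Let $C$ be a compact surface of genus at least $2$, and let $\widehat C$ be
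obtained by capping one boundary component $\delta$ with a disk. The Birman
sequence \cite[\S 4.2.5]{FM12} reads
\begin{equation}\label{eq:Birman}
\pi_1\big(UT\widehat C\big)\stackrel{\Push}{\longrightarrow}
\calM(C)\longrightarrow\calM(\widehat C)\longrightarrow 1,
\end{equation}
where $UT$ denotes the unit tangent bundle. The map $\Push$ is equivariant and
sends the fiber to $T_\delta^{\pm1}$. It sends the tangent lift of a simple loop
$u$ through the center of the disk to $T_{u_+}T_{u_-}^{-1}$, where $u_+$ and
$u_-$ bound a neighborhood of $u$ containing the disk. (Whether $\Push$ preserves
or reverses products will not matter.)

\begin{lemma}\label{lem:boundary}
Let $g\geq 3$. If $\calI_g$ is generated by $r$ elements, then $\calI_g^1$ is
generated by $r+2g+1$ elements. If the former are BP-maps, the latter can be
chosen to be BP-maps.
\end{lemma}

\begin{proof}
By \eqref{eq:Birman}, the kernel of the surjection $\calI_g^1\to\calI_g$ is the
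image of $\pi_1(UT\Sigma_g)$. Take $2g$ standard generators of
$\pi_1(\Sigma_g)$. Among them are two simple loops $u,u'$ in different handles
whose product $uu'$ is simple and non-separating. The tangent lifts of the $2g$
generators and of $uu'$ push to $2g+1$ BP-maps. By the lantern relation, the
BP-maps associated with $u$, $u'$ and $uu'$ generate a subgroup containing the
boundary twist. Hence these $2g+1$ BP-maps generate the kernel. Finally, every
BP-map of $\Sigma_g$ lifts to a BP-map of $\Sigma_g^1$.
\end{proof}

Theorem~\ref{th:Johnson}\,(i) and Lemma~\ref{lem:boundary} give both
inequalities \eqref{eq:lower}. So it remains to generate $\calI_g$ by $N_g$
BP-maps.

\subsection{The stabilizer of a non-separating curve}

Let $g=h+1$, and let $\alpha,\beta\subset\Sigma_g$ be as in
Theorem~\ref{th:Putman}. We identify the complement of a regular neighborhood of
$\alpha\cup\beta$ with $\Sigma_h^1$, and we view $\calI_h^1$ as a subgroup of
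$\calI_g$. The next lemma is known \cite{Pu07,Pu12}; we recall the argument to
have the formulas at hand.

\begin{lemma}\label{lem:stabilizer}
There is a homomorphism $P_\alpha:[\pi,\pi]\to(\calI_g)_\alpha$ with the
following properties.
\begin{enumerate}
\item The group $(\calI_g)_\alpha$ is generated by $\calI_h^1$ and the image of
$P_\alpha$.
\item We have $f\,P_\alpha(k)\,f^{-1}=P_\alpha(f(k))$ for all $f\in\calI_h^1$
and $k\in[\pi,\pi]$.
\item We have $P_\alpha(\zeta)\in\calI_h^1$. If $k$ is a handle loop, then
$P_\alpha(k)$ is the product of a BP-map and an element of $\calI_h^1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Cut $\Sigma_g$ along $\alpha$ to get a surface $C$ with boundary components
$\alpha_+$ and $\alpha_-$, and cap $\alpha_+$. The surface $\widehat C$ is the
union of $\Sigma_h^1$ and a collar. An arc in the collar from the center of the
cap to $\star$ identifies $\pi_1(\widehat C)$ with $\pi$, equivariantly for
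$\calM_h^1$. Moreover $\calM_h^1$ splits \eqref{eq:Birman}. So every element of
$(\calI_g)_\alpha$ can be written $\Push(p)\,f$, with
$p\in\pi_1(UT\widehat C)$ and $f\in\calM_h^1$.

Let $a,b$ be the homology classes of $\alpha,\beta$, and let $\bar p\in\pi$ be
the projection of $p$. The mapping class $\Push(p)$ fixes $a$, acts trivially on
$a^\perp/\langle a\rangle=H_1(\Sigma_h^1)$, and adds $\pm[\bar p]$ to $b$ modulo
$a$. Therefore $\Push(p)\,f\in\calI_g$ forces $f\in\calI_h^1$ and
$\bar p\in[\pi,\pi]$. Conversely, if $\bar p\in[\pi,\pi]$, then $\Push(p)$ acts
on homology like a power of $T_\alpha$. Since the fiber is sent to
$T_\alpha^{\pm1}$, each $k\in[\pi,\pi]$ has exactly one lift $p$ with
$\Push(p)\in\calI_g$. We let $P_\alpha(k)$ be $\Push(p)$, or its inverse if
$\Push$ reverses products. This gives (1), and (2) follows from the equivariance
of $\Push$ and the uniqueness of the lift.

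If $k$ is a simple loop bounding a subsurface $S$ of $\Sigma_h^1$, then
$$
P_\alpha(k)^{\pm1}=T_{\alpha'}\,T_\alpha^{-1}\,T_{\partial S}^{-1},
$$
where $\alpha'$ is a band sum of $\alpha_+$ and $\partial S$. Indeed, the
right-hand side is the push of a lift of $k^{\pm 1}$ and lies in $\calI_g$. Here
$T_{\partial S}\in\calI_h^1$, and it commutes with the other two twists. For a
handle loop, $T_{\alpha'}T_\alpha^{-1}$ is a BP-map. For $k=\zeta$, the curve
$\alpha'$ is parallel to $\alpha_-$, so that $T_{\alpha'}T_\alpha^{-1}=1$. This
proves~(3).
\end{proof}

\subsection{Induction on the genus}\label{subsec:induction}

The case $g=3$ is Theorem~\ref{th:Johnson}\,(ii). Let $h\geq 3$, and assume that
$\calI_h$ is generated by $N_h$ BP-maps. By Lemma~\ref{lem:boundary}, the group
$\calI_h^1$ is generated by a set $X$ of $N_h+2h+1$ BP-maps, which are also
BP-maps of $\Sigma_{h+1}$.

Let $X_\alpha$ consist of the $2h^2+h$ BP-maps that
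Lemma~\ref{lem:stabilizer}\,(3) associates with the handle loops of Theorem~B,
and let $\Gamma$ be the group generated by $X\cup X_\alpha$. It contains
$\calI_h^1$. By Lemma~\ref{lem:stabilizer}\,(2) and (3), the subgroup
$P_\alpha^{-1}(\Gamma)$ of $[\pi,\pi]$ is $\calI_h^1$-invariant and contains
$\zeta$ and all these handle loops. By Theorem~B it equals $[\pi,\pi]$. Hence
\begin{equation}\label{eq:stabilizer}
(\calI_{h+1})_\alpha=\langle X\cup X_\alpha\rangle.
\end{equation}
In the same way $(\calI_{h+1})_\beta=\langle X\cup X_\beta\rangle$, for the same
set $X$ and a set $X_\beta$ of $2h^2+h$ BP-maps. By Theorem~\ref{th:Putman}, the
group $\calI_{h+1}$ is generated by $X\cup X_\alpha\cup X_\beta$. The number of
these BP-maps is at most
$$
\binom{2h+1}{3}+\binom{2h+1}{1}+2\binom{2h+1}{2}=\binom{2h+3}{3}=N_{h+1}.
$$
This proves Theorem~A.

\section{Proof of Theorem~B}\label{sec:B}

In this section $h\geq 3$ is fixed. We write $\calM:=\calM_h^1$,
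$\calI:=\calI_h^1$ and $H:=H_1(\Sigma_h^1)$.

\subsection{Geometric bases}

A free basis $(x_1,y_1,\dots,x_h,y_h)$ of $\pi$ is \emph{geometric} if
$$
\zeta=\gamma_1\gamma_2\cdots\gamma_h,\qquad\hbox{where } \gamma_i:=[x_i,y_i].
$$
By the Dehn--Nielsen--Baer theorem for bordered surfaces \cite{ZVC80}, $\calM$
is the group of automorphisms of $\pi$ that fix $\zeta$. So $\calM$ acts simply
transitively on geometric bases, and the handle loops form the $\calM$-orbit of
$\gamma_1$. Given a geometric basis, we set
$$
x_i':=y_ix_i^{-1}y_i^{-1}\quad\hbox{(so that $\gamma_i=x_ix_i'$)}
\qquad\hbox{and}\qquad F_i:=\langle x_i,y_i\rangle.
$$
The homology classes $a_i,b_i$ of $x_i,y_i$ form a symplectic basis of $H$; we
orient the surface so that $\omega(a_i,b_i)=1$. Every symplectic basis arises in
this way, because $\calM\to\Sp(H)$ is onto. The same fact applies to the
subsurface that carries a block of consecutive pairs $(x_i,y_i)$. Thus any
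symplectic change of basis within such a block can be realized by changing only
the pairs of that block.

One checks directly that each of the following operations produces a new
geometric basis:
\begin{itemize}
\item[(M1)] replacing $(x_i,y_i)$ by $(x_i,\,y_ix_i^n)$ with $n\in\Z$, or by
$(y_i^{-1},\,y_ix_i)$;
\item[(M2)] moving $(x_i,y_i)$ to the first place, and replacing each
$u\in\{x_1,y_1,\dots,x_{i-1},y_{i-1}\}$ by $\gamma_i^{-1}u\gamma_i$;
\item[(M3)] replacing $(x_i,y_i)$ by $(x_i,\,(\gamma_{i+1}\cdots\gamma_h)^{-1}y_i)$
and moving it to the last place, and replacing each
$u\in\{x_{i+1},y_{i+1},\dots,x_h,y_h\}$ by $x_iux_i^{-1}$.
\end{itemize}
We shall also use the endomorphism $\tau$ of $\pi$ defined by
\begin{equation}\label{eq:tau}
y_1\mapsto c\,y_1,\qquad x_2\mapsto c\,x_2\,c^{-1},\qquad y_2\mapsto y_2\,c^{-1},
\qquad\hbox{where } c:=x_1'x_2.
\end{equation}
Here and below, the basis elements that are not listed are fixed. The map $\tau$
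conjugates $x_1'$ and $x_2$ by $c$, and fixes $x_2'$. So it fixes $c$ and
$\zeta=x_1\,c\,x_2'\,\gamma_3\cdots\gamma_h$. It is onto, hence invertible, so
$\tau\in\calM$.

\subsection{Strategy for the proof of Theorem~B}

A \emph{plane} is a submodule $\langle u,z\rangle$ of $H$ with $\omega(u,z)=1$.
Planes classify the $\calI$-orbits of handle loops, by the following based
version of a theorem of Johnson \cite{Jo80b}.

\begin{lemma}\label{lem:orbits}
Let $m\in\{1,2\}$. As the geometric basis varies, the $\calI$-orbit of
$\gamma_1\cdots\gamma_m$ depends only on the submodule
$\langle a_1,b_1,\dots,a_m,b_m\rangle$ of $H$.
\end{lemma}

\begin{proof}
Take two geometric bases giving the same submodule. They also give the same
orthogonal complement. By changing the first $m$ pairs and the last $h-m$ pairs
of one of them separately, we can make the two symplectic bases of $H$ equal.
This does not alter $\gamma_1\cdots\gamma_m$. The two geometric bases then differ
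by an element of $\calI$.
\end{proof}

For a plane $W$, let $\calO(W)$ be the $\calI$-orbit of $\gamma_1$, for any
geometric basis with $\langle a_1,b_1\rangle=W$. We have
$f(\calO(W))=\calO(f_*W)$ for $f\in\calM$, and
$\gamma_i\in\calO(\langle a_i,b_i\rangle)$ by (M2). If $L$ is an
$\calI$-invariant subgroup of $\pi$, each $\calO(W)$ is either contained in $L$
or disjoint from it. We set
$$
\calW(L):=\{\hbox{planes } W \,:\, \calO(W)\subset L\}.
$$

\begin{definition}
A set $\calW$ of planes is \emph{saturated} if, whenever three terms of one of
the following quadruples belong to $\calW$, so does the remaining term:
\begin{itemize}
\item[(O)] $(W_1,\,W_2,\,W_3,\,W_4)$, where $W_1\perp W_2$, $W_3\perp W_4$ and
$W_1\oplus W_2=W_3\oplus W_4$;
\item[(P)] $\big(\langle u,z\rangle,\,\langle u,z+v\rangle,\,
\langle u,z+w\rangle,\,\langle u,z+v+w\rangle\big)$, where $\omega(u,z)=1$, the
vectors $v,w$ lie in $\langle u,z\rangle^\perp$, $v$ is primitive and
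$\omega(v,w)=0$. \hfill $\blacksquare$
\end{itemize}
\end{definition}

Fix a symplectic basis $(a_i,b_i)_i$ of $H$, and set $a_i^*:=b_i$ and
$b_i^*:=-a_i$. Thus $\omega(s,s^*)=1$ for every basis vector $s$. Consider the
following planes, with indices read modulo $h$ in $(\calP_3)$:
\begin{itemize}
\item[$(\calP_1)$] $\langle a_i,b_i\rangle$, for $1\leq i\leq h$;
\item[$(\calP_2)$] $\langle s,\,s^*+t\rangle$, for $s\in\{a_i,b_i\}$,
$t\in\{a_j,b_j\}$ and $1\leq i<j\leq h$;
\item[$(\calP_3)$] $\langle s,\,s^*+a_{i+1}+b_{i+1}\rangle$, for
$s\in\{a_i,b_i\}$ and $1\leq i\leq h$;
\item[$(\calP_4)$] $\langle a_1+b_1,\,b_1+a_2+b_2\rangle$.
\end{itemize}
There are $h+2h(h-1)+2h+1=2h^2+h+1$ of them. The next three propositions are
proved in \S\ref{subsec:relations}, \S\ref{subsec:planes} and
\S\ref{subsec:loops}, respectively.

\begin{proposition}\label{prop:saturated}
For every $\calI$-invariant subgroup $L$ of $\pi$, the set $\calW(L)$ is
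saturated.
\end{proposition}

\begin{proposition}\label{prop:planes}
A saturated set that contains $(\calP_1)$--$(\calP_4)$ contains every plane.
\end{proposition}

\begin{proposition}\label{prop:loops}
The handle loops generate $[\pi,\pi]$.
\end{proposition}

They imply Theorem~B as follows. Choose a handle loop in $\calO(W)$ for each of
the $2h^2+h$ planes $W\neq\langle a_1,b_1\rangle$ of the list. Let $L$ be the
subgroup of $[\pi,\pi]$ generated by their $\calI$-orbits and $\zeta$; it is
$\calI$-invariant. For a geometric basis over $(a_i,b_i)_i$, the group $L$
contains $\gamma_2,\dots,\gamma_h$, hence also
$\gamma_1=\zeta\,(\gamma_2\cdots\gamma_h)^{-1}$. So $\calW(L)$ contains the whole
list. By Propositions~\ref{prop:saturated} and~\ref{prop:planes}, $L$ contains
every handle loop, and Proposition~\ref{prop:loops} gives $L=[\pi,\pi]$.

\begin{remark}\label{rem:Boolean}
The list is dictated by the Birman--Craggs homomorphisms. For $u\in H$, let
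$\bar u$ be the function ``evaluation at $u$'' on quadratic refinements of
$\omega$ modulo $2$, so that $\overline{u+v}=\bar u+\bar v+\omega(u,v)$. A plane
$\langle u,z\rangle$ determines the Boolean polynomial $\bar u\,\bar z$. The
planes $(\calP_1)$, $(\calP_2)$, $(\calP_3)$, $(\calP_4)$ contribute in turn the
monomials $\bar a_i\bar b_i$, $\bar s\,\bar t$, $\bar s$ and $1$, modulo those
already obtained. So they give a basis of the Boolean polynomials of degree at
most $2$. \hfill $\blacksquare$
\end{remark}

\subsection{Two relations between handle loops}\label{subsec:relations}

\begin{proof}[Proof of Proposition~\ref{prop:saturated}]
For each quadruple $(W_1,W_2,W_3,W_4)$ of type (O) or (P), we exhibit elements
$k_i\in\calO(W_i)$ satisfying a relation in which each $k_i$ occurs exactly
once. If three of them lie in $L$, then so does the fourth.

Consider a quadruple of type (O). Choose a geometric basis whose first two
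pairs span $W_1$ and $W_2$, and another whose first two pairs span $W_3$ and
$W_4$. By Lemma~\ref{lem:orbits}, after applying an element of $\calI$ to the
second basis, the two bases have the same product $\gamma_1\gamma_2$. This is a
relation $k_1k_2=k_3k_4$.

Consider now a quadruple of type (P). Choose a geometric basis with $a_1=u$,
$b_1=z$ and $a_2=v$. Then $w$ lies in
$\langle a_2,a_3,b_3,\dots,a_h,b_h\rangle$. The mapping class $\tau$ of
\eqref{eq:tau} sends $\langle a_1,b_1\rangle$ to $\langle a_1,b_1+a_2\rangle$,
and
\begin{equation}\label{eq:delta}
\gamma_1^{-1}\,\tau(\gamma_1)=(x_1')^{-1}\,c\,x_1'\,c^{-1}=[x_2,x_1'].
\end{equation}
Say that $\phi\in\calM$ \emph{translates by $w$} if $\phi_*(a_1)=a_1$ and
$$
\phi_*(b_1+\lambda)\equiv b_1+\lambda+w \pmod{a_1}
\qquad\hbox{for all }\lambda\in\langle a_1,b_1\rangle^\perp.
$$
We claim that some $\phi\in\calM$ fixes $x_1'$ and $x_2$ and translates by $w$.
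Such a $\phi$ fixes the element \eqref{eq:delta}, so that
$$
\gamma_1^{-1}\cdot\tau(\gamma_1)=\phi(\gamma_1)^{-1}\cdot\phi\tau(\gamma_1).
$$
The four handle loops in this relation lie over the four planes of the
quadruple, as required.

The vectors $w$ for which the claim holds form a group. It is therefore enough
to treat $w=a_j$ for $j\geq 2$, and $w=-b_j$ for $j\geq 3$. For $j\geq 2$, set
$$
m:=x_1'\,\gamma_2\cdots\gamma_{j-1}\,x_j
\qquad\hbox{and}\qquad
d:=x_1\cdot{}^m x_j',
$$
so that $\zeta=d\,m\,\gamma_{j+1}\cdots\gamma_h$. Define $\phi_j$ by
$$
x_1\mapsto d\,x_1\,d^{-1},\qquad y_1\mapsto y_1\,d^{-1},\qquad
y_j\mapsto (m^{-1}d\,m)\,y_j\,x_j.
$$
It fixes $x_1'$, $x_2$ and $m$, and it conjugates both $x_1$ and ${}^mx_j'$ by
$d$. So it fixes $d$ and $\zeta$. It is onto, hence $\phi_j\in\calM$. The
homology class of $d$ is $a_1-a_j$, so $\phi_j$ acts on $H$ by
$$
b_1\mapsto b_1-a_1+a_j,\qquad b_j\mapsto b_j+a_1.
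$$
Thus $\phi_j$ translates by $a_j$. For $j\geq 3$, let $\epsilon_j\in\calM$ be the
move $(x_j,y_j)\mapsto(y_j^{-1},y_jx_j)$. Then $\epsilon_j\phi_j\epsilon_j^{-1}$
fixes $x_1'$ and $x_2$ and translates by $-b_j$. This proves the claim.
\end{proof}

\subsection{A finite generating system of planes}\label{subsec:planes}

Let $\calW$ be a saturated set of planes. A primitive vector $u\in H$ is
\emph{full} if every plane containing $u$ belongs to $\calW$. We shall show that
all primitive vectors are full when $\calW$ contains $(\calP_1)$--$(\calP_4)$.

\begin{lemma}\label{lem:criterion}
Let $\omega(u,z)=1$, and let $(e_j,f_j)_{1\leq j\leq h-1}$ be a symplectic basis
of $\Lambda:=\langle u,z\rangle^\perp$. Assume that
$\langle u,z+\lambda\rangle\in\calW$ for $\lambda=0$, for each basis vector
$\lambda$, and for $\lambda=e_1+f_1$. Then $u$ is full.
\end{lemma}

\begin{proof}
Every plane containing $u$ has the form $\langle u,z+\lambda\rangle$ with
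$\lambda\in\Lambda$. So we must show that the set
$Y:=\{\lambda\in\Lambda:\langle u,z+\lambda\rangle\in\calW\}$ is all of
$\Lambda$.

For $v\in\Lambda$ primitive and $n\in\Z$, call $(v,n)$ a \emph{step} if there is
a $p\in Y$ with $p+v\in Y$ and $\omega(v,p)=n$. If $(v,n)$ is a step, then
\begin{equation}\label{eq:step}
q\in Y\iff q+v\in Y\qquad\hbox{for all $q\in\Lambda$ with $\omega(v,q)=n$.}
\end{equation}
To see this, apply (P) with $z+p$ in place of $z$, and with the vectors $v$ and
$q-p$, each corrected by a multiple of $u$ so as to be orthogonal to $z+p$. Since
$\omega(v,q+v)=\omega(v,q)$, the equivalence \eqref{eq:step} can be iterated.

As $0\in Y$, the pair $(v,0)$ is a step for each primitive $v\in Y$, and in
particular for each basis vector. So $Y$ contains every integral combination of
two basis vectors that belong to different pairs $(e_j,f_j)$. Moreover $(e_1,1)$
is a step, because $f_1$ and $e_1+f_1$ lie in $Y$.

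Let $s,t$ be basis vectors in different pairs, and assume that $(t,1)$ is a
step. We claim that $(s,n)$ is a step for every $n\in\Z$. With $e_j^*:=f_j$ and
$f_j^*:=-e_j$, set
$$
q:=n\,s^*+t^*\qquad\hbox{and}\qquad v:=s-n\,t.
$$
Both vectors lie in $Y$, $v$ is primitive, and $\omega(v,q)=n-n=0$. The step
$(v,0)$ gives $q+v\in Y$. Since $\omega(t,q+v)=1$, the step $(t,1)$ then gives
$q+v+n\,t=q+s\in Y$. As $\omega(s,q)=n$, the claim follows.

We apply the claim with $t=e_1$, and then with $t=e_2$, which exists because
$h\geq 3$. We find that $(s,n)$ is a step for all basis vectors $s$ and all $n$.
By \eqref{eq:step}, $Y$ is invariant under translation by $\Lambda$, so
$Y=\Lambda$.
\end{proof}

\begin{lemma}\label{lem:shear}
Let $\omega(u,z)=1$ and $\langle u,z\rangle\in\calW$. If
$t\in\langle u,z\rangle^\perp$ is full, then $\langle u,z+t\rangle\in\calW$.
\end{lemma}

\begin{proof}
Choose a plane $V\subset\langle u,z\rangle^\perp$ containing $t$. The orthogonal
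complement $V'$ of $\langle u,z+t\rangle$ in $\langle u,z\rangle\oplus V$ is also
a plane containing $t$. So $V,V'\in\calW$, and (O) applies.
\end{proof}

\begin{lemma}\label{lem:isotropic}
If an isotropic direct summand of $H$ has a basis of full vectors, then all its
primitive vectors are full.
\end{lemma}

\begin{proof}
The opposite of a full vector is full, and any two bases are related by
elementary operations. So it suffices to prove that $u_1+u_2$ is full when
$u_1,u_2$ are full and form a basis of an isotropic direct summand. Extend them
to a symplectic basis $(u_j,z_j)_{1\leq j\leq h}$ of $H$.

Let $z\in H$ satisfy $\omega(u_1,z)=1$ and $\omega(u_2,z)=0$. The plane
$\langle -z,u_1\rangle$ belongs to $\calW$, and $u_2$ is orthogonal to it. By
Lemma~\ref{lem:shear}, $\langle u_1+u_2,z\rangle\in\calW$. By symmetry, the same
holds if $\omega(u_1,z)=0$ and $\omega(u_2,z)=1$.

Now $\langle u_1+u_2,z_1\rangle^\perp$ has the symplectic basis formed by the
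pairs $(u_j,z_j)$ for $j\geq 3$ and the pair $(u_2,z_2-z_1)$. By the previous
paragraph, $\langle u_1+u_2,z_1+\lambda\rangle\in\calW$ when $\lambda$ is $0$,
one of these basis vectors, or $u_3+z_3$. So $u_1+u_2$ is full by
Lemma~\ref{lem:criterion}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:planes}]
We first show that the basis vectors are full. Let $s\in\{a_i,b_i\}$ and
$t\in\{a_j,b_j\}$ with $i\neq j$. The planes $\langle s,s^*+t\rangle$ and
$\langle t,t^*+s\rangle$ are orthogonal, and their sum is
$\langle a_i,b_i\rangle\oplus\langle a_j,b_j\rangle$. One of them is in
$(\calP_2)$, so both belong to $\calW$ by $(\calP_1)$ and (O). Together with
$(\calP_1)$ and $(\calP_3)$, this gives the hypotheses of
Lemma~\ref{lem:criterion} for $(u,z)=(s,s^*)$. Hence $s$ is full.

Next, take $(u,z)=(a_1+b_1,b_1)$, so that
$\langle u,z\rangle=\langle a_1,b_1\rangle\in\calW$. By Lemma~\ref{lem:shear},
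$\langle u,z+t\rangle\in\calW$ for each $t\in\{a_2,b_2,\dots,a_h,b_h\}$. With
$(\calP_4)$, Lemma~\ref{lem:criterion} shows that $a_1+b_1$ is full.

Assume that $a_j+b_j$ is full, and let $i\neq j$. Let
$p,p'\in\langle a_i,b_i\rangle$ be full vectors with $\omega(p,p')=1$. Each of
the pairs
$$
(p,\ b_j),\qquad (p',\ a_j),\qquad (p+b_j,\ p'+a_j),\qquad
(p+p'+a_j+b_j,\ a_j+b_j)
$$
is a basis of an isotropic direct summand. Applying Lemma~\ref{lem:isotropic} to
them in this order, we find that $p+p'$ is full. So the symplectic bases
$(p,p')$ of $\langle a_i,b_i\rangle$ made of full vectors are permuted by
$(p,p')\mapsto(p,p+p')$ and $(p,p')\mapsto(p',-p)$. These two operations generate
$\operatorname{SL}_2(\Z)$ as a monoid. Hence every primitive vector of
$\langle a_i,b_i\rangle$ is full. We use this for $j=1$, and then for $j=2$, to
cover all $i$.

Finally, any vector of $H$ is a combination of vectors $p_1,\dots,p_h$, where
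$p_i$ is primitive in $\langle a_i,b_i\rangle$. These form a basis of an
isotropic direct summand. By Lemma~\ref{lem:isotropic}, all primitive vectors
of $H$ are full, so $\calW$ contains every plane.
\end{proof}

\subsection{Generation of $[\pi,\pi]$ by handle loops}\label{subsec:loops}

Let $\calH\subset[\pi,\pi]$ be the subgroup generated by the handle loops. It is
$\calM$-invariant. For a closed surface, the commutator subgroup is known to be
generated by simple separating loops \cite{Pu07}. Our base point lies on the
boundary, so a conjugate of a handle loop need not be a handle loop, and the
normality of $\calH$ has to be proved.

\begin{lemma}\label{lem:lasso}
For every geometric basis, every $i$, every $n\in\Z$ and every word $w$ in the
elements $x_j,y_j$ with $j\neq i$, we have $[x_i^n,w]\in\calH$.
\end{lemma}

\begin{proof}
Let $Q$ be the subgroup generated by all basis elements except $y_i$, and let
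$N$ be the normal closure of $x_i$ in $Q$. We shall prove that
$N\cap[\pi,\pi]\subset\calH$. The move (M3) changes neither $Q$ nor $N$, so we
can assume that $i=h$.

Then $Q=\pi_1(R,\star)$ for a subsurface $R$ of genus $h-1$ with two boundary
components. The component $\partial_0R$ contains $\star$ and represents
$\zeta_R:=\gamma_1\cdots\gamma_{h-1}x_h$. The other one, $\partial_1R$, is freely
homotopic to $x_h$. For a path $t$ in $R$ from $\star$ to a fixed point of
$\partial_1R$, let $\ell(t)$ be the loop that follows $t$, turns once around
$\partial_1R$ and returns along $t$. These loops are the conjugates of $x_h$ in
$Q$, and $x_h=\ell(t_0)$ for an embedded arc $t_0$.

The group $N$ is generated by the $\ell(t)$ with $t$ embedded. This is the
classical finger-move argument, by induction on the number of double points of a
generic path $t:[0,1]\to R$. Let $r_2$ be the last time at which $t$ goes through
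a double point, and let $r_1<r_2$ be the other time at that point. Let $t_1$ be
$t|_{[0,r_1]}$ followed by $t|_{[r_2,1]}$. Let $t_2$ be obtained from $t$ by
pulling the strand at time $r_1$ along $t|_{[r_2,1]}$ and across the hole
$\partial_1R$. Both paths have fewer double points than $t$, and $t_2$ is
homotopic to $\ell(t_1)^{\pm1}\,t$. So $\ell(t)$ is the conjugate of $\ell(t_2)$
by $\ell(t_1)^{\mp1}$, which completes the induction.

The group $\calM(R)$ acts on $\pi$ and preserves $\calH\cap Q$. It fixes $\zeta$
and $\zeta_R$, hence also $x_h'=\zeta_R^{-1}\zeta$. If $t$ is embedded, then
$\ell(t)=f(x_h)$ for some $f\in\calM(R)$, so that
$$
\ell(t)\,x_h^{-1}=f(\gamma_h)\,\gamma_h^{-1}\ \in\ \calH\cap Q.
$$
The Dehn twist along $\partial_0R$ acts on $Q$ as conjugation by
$\zeta_R^{\pm1}$. So $\zeta_R$ normalizes $\calH\cap Q$. Since
$\gamma_1\cdots\gamma_{h-1}\in\calH\cap Q$, the element $x_h$ normalizes it too.
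Therefore $(\calH\cap Q)\,\langle x_h\rangle$ is a subgroup, and it contains $N$.
Its null-homologous elements lie in $\calH$, as required.
\end{proof}

\begin{lemma}\label{lem:handle}
For every geometric basis and every $i$, we have $[F_i,F_i]\subset\calH$.
\end{lemma}

\begin{proof}
By (M2) we can assume that $i=1$. We use the second handle as a spare one. By
(M1), each $(y_2x_2^n)^{-1}$ can take the place of $x_2$ in a geometric basis
with the same first pair. So Lemma~\ref{lem:lasso} gives
$[y_2x_2^n,w]\in\calH$ for all $n\in\Z$ and $w\in F_1$. Let $N_0$ be the kernel
of the natural map $F_1*\langle x_2\rangle\to F_1\times\langle x_2\rangle$. It is
generated by the commutators $[x_2^n,w]$ with $w\in F_1$. From the identities
$$
{}^{y_2}[x_2^n,w]=[y_2x_2^n,w]\,[y_2,w]^{-1}
\qquad\hbox{and}\qquad {}^{y_2}w=[y_2,w]\,w,
$$
we deduce that
\begin{equation}\label{eq:spare}
{}^{y_2}(\nu\,w)\in\calH\iff w\in\calH
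\qquad\hbox{for all $\nu\in N_0$ and $w\in F_1$.}
\end{equation}

Let $k\in[F_1,F_1]$. By \eqref{eq:tau}, we have
$\tau({}^{y_2}k)={}^{y_2}\big(c^{-1}\tau(k)\,c\big)$. The element
$c^{-1}\tau(k)\,c$ lies in $F_1*\langle x_2\rangle$ and is null-homologous.
Setting $x_2=1$ in it gives
$$
k':=(x_1')^{-1}\,\theta(k)\,x_1',
$$
where $\theta\in\calM$ is the move $y_1\mapsto x_1'y_1=y_1x_1^{-1}$. Hence
$c^{-1}\tau(k)\,c\in N_0\,k'$. Using \eqref{eq:spare} twice, we get
$$
k\in\calH\iff{}^{y_2}k\in\calH\iff\tau({}^{y_2}k)\in\calH\iff k'\in\calH.
$$
Since $\theta$ preserves $\calH\cap F_1$, this shows that $x_1'$ normalizes
$\calH\cap F_1$. So does $\gamma_1$, and hence so does
$x_1=\gamma_1(x_1')^{-1}$. The normalizer is invariant under the moves (M1), so
it also contains $y_1$. Thus $\calH\cap F_1$ is a normal subgroup of $F_1$
containing $[x_1,y_1]$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:loops}]
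Set $A_m:=F_1*\cdots*F_m$. We prove by induction on $m$ that
$[A_m,A_m]\subset\calH$. The case $m=1$ is Lemma~\ref{lem:handle}. For $m\geq 2$,
the group $[A_m,A_m]$ is generated by $[A_{m-1},A_{m-1}]$, by $[F_m,F_m]$, and by
the commutators $[w,z]$ with $w\in A_{m-1}$ and $z\in F_m$. Only the last
elements need to be considered.

Every homology class is a multiple of a primitive one. So, after changing the
first $m-1$ pairs and the $m$-th pair of the geometric basis separately, we can
write
$$
w=k\,x_1^p\qquad\hbox{and}\qquad z=k'\,x_m^q,
$$
where $k\in[A_{m-1},A_{m-1}]\subset\calH$ and $k'\in[F_m,F_m]\subset\calH$. By
\eqref{eq:comm},
$$
[w,z]={}^k[x_1^p,z]\cdot[k,k']\cdot{}^{k'}[k,x_m^q].
$$
Both $[x_1^p,z]$ and $[k,x_m^q]$ belong to $\calH$ by Lemma~\ref{lem:lasso}.
Hence $[w,z]\in\calH$.
\end{proof}

\section{Ranks of some related groups}\label{sec:further}

The inequalities \eqref{eq:lower} come from homology with coefficients in
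$\Z_2$. To be precise, let $\calI_{g,1}$ be the Torelli group of $\Sigma_g$ with
one puncture. The kernel of $\calI_g^1\to\calI_{g,1}$ is cyclic, and the kernel
of $\calI_{g,1}\to\calI_g$ has $2g$ generators. So Theorem~\ref{th:Johnson}\,(i)
and Theorem~A give, for $g\geq 3$,
\begin{equation}\label{eq:squeeze}
\begin{split}
N_g+2g+1\ &\leq\ \dim H_1(\calI_g^1;\Z_2)\ \leq\ \dim H_1(\calI_{g,1};\Z_2)+1\\
&\leq\ \dim H_1(\calI_g;\Z_2)+2g+1\ \leq\ N_g+2g+1.
\end{split}
\end{equation}
All these inequalities are therefore equalities. The three dimensions were first
computed by Johnson \cite{Jo85}; see \cite{BMP26} for a recent proof.

\subsection{Stabilizers of curves}

\begin{corollary}\label{cor:stabilizer}
Let $g\geq 4$, and let $\alpha$ be a non-separating curve in $\Sigma_g$. Then
$$
\rk\,(\calI_g)_\alpha=\binom{2g-1}{3}+\binom{2g}{2}.
$$
\end{corollary}

\begin{proof}
By \eqref{eq:squeeze}, the generating set $X\cup X_\alpha\cup X_\beta$ of
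\S\ref{subsec:induction} has exactly $N_g$ elements and maps to a basis of
$H_1(\calI_g;\Z_2)$. So the generating set $X\cup X_\alpha$ of
\eqref{eq:stabilizer} is linearly independent there, and it has minimal
cardinality. With $h=g-1$, this cardinality is
$N_h+(2h+1)+(2h^2+h)=\binom{2h+1}{3}+\binom{2h+2}{2}$.
\end{proof}

In particular, the number $2h^2+h$ in Theorem~B cannot be lowered.

\subsection{Several punctures and boundary components}

Consider a surface of genus $g$ with $n$ punctures and $b$ boundary components.
Let $\calI_{g,n}^b$ be the subgroup of its pure mapping class group that acts
trivially on the homology of the closed surface $\Sigma_g$ obtained by filling
them in.

\begin{corollary}\label{cor:general}
For $g\geq 3$ and $n,b\geq 0$, we have
$$
\rk\calI_{g,n}^b=\binom{2g+1}{3}+2g\,n+(2g+1)\,b.
$$
\end{corollary}

\begin{proof}
The kernel of $\calI_{g,n}^b\to\calI_g$ is an extension of the pure braid group
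of $\Sigma_g$ on $n+b$ strands by the group generated by the $b$ boundary twists.
This braid group is generated by $2g$ elements per strand \cite{Bi69}. With
Theorem~A, we get the upper bound.

For the lower bound, keep one puncture or boundary component at a time. This
defines a homomorphism from $\calI_{g,n}^b$ to the fiber product, over
$H_1(\calI_g;\Z_2)$, of $n$ copies of $H_1(\calI_{g,1};\Z_2)$ and $b$ copies of
$H_1(\calI_g^1;\Z_2)$. It is onto, because the kernel of each factor over
$H_1(\calI_g;\Z_2)$ is covered by pushing the corresponding puncture or boundary
component, and such a push is trivial in all the other factors. By
\eqref{eq:squeeze}, the fiber product has dimension $N_g+2g\,n+(2g+1)\,b$.
\end{proof}

\end{document}
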